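\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\CO}{\mathcal O}\newcommand{\p}{\mathfrak p}\renewcommand{\b}{\mathfrak b}
\newcommand{\wh}{\widehat}\newcommand{\LL}{{}^L\!}
\newcommand{\oU}{\operatorname{U}}\newcommand{\oO}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}\newcommand{\oH}{\operatorname{H}}
\newcommand{\Gal}{\operatorname{Gal}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\mathrm{disc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Limits of discrete series]{Automorphic induction for simple groups and automorphy of limits of discrete series}
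\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_0$ be a simple linear Lie group with a compact Cartan subgroup. We prove that every limit of discrete series of $G_0$, including the totally degenerate ones, occurs on a compact arithmetic quotient, and also in the cuspidal spectrum of a noncompact one. For types $G_2$, $F_4$ and $E_8$, it occurs on a finite cover of every quotient of finite volume. This follows from an extension of the construction of Hecke and Maass to all simple types: sufficiently ramified characters of $\oU(1)^r$ transfer to cuspidal representations, with any prescribed member of the Archimedean L-packet. The proof is a congruence modulo $2$ between the stable part and an endoscopic part of the trace formula.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Limits of discrete series}
Let $G_0$ be the group of real points of a simply connected, absolutely almost simple algebraic group over $\R$. Assume that $G_0$ is noncompact and has a compact Cartan subgroup $T_0$. Let $K\supset T_0$ be a maximal compact subgroup, and write $\mathfrak g\supset\mathfrak t$ for the complexified Lie algebras of $G_0\supset T_0$. Take a Borel subalgebra $\b\supset\mathfrak t$, with half sum of positive roots $\rho$, and a $\b$-dominant character $\lambda$ of $T_0$. In the notation of \cite[Section 1.2]{Sun}, cohomological induction gives a $(\mathfrak g,K)$-module
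\[
 \pi(\lambda,\b):=\Pi^{\mathfrak g,K}_{\bar\b,T_0}(\lambda+\rho)
\]
of infinitesimal character $\lambda$. It is either zero, or irreducible and tempered \cite{KZ}. We call the nonzero ones \emph{limits of discrete series}. They belong to the discrete series exactly when $\lambda$ is regular. They are called degenerate when $\lambda$ is orthogonal to a compact root, and totally degenerate when $\lambda=0$.

Arithmetic applications of cohomological induction, such as the modular symbols studied in \cite{Sun}, start from an automorphic representation with a prescribed cohomologically induced component at infinity. Thus one needs to know that such representations exist. For the discrete series this follows from limit multiplicity formulas \cite{DW,Cl}. Many other representations of regular infinitesimal character have been realized by theta series, geometric cycles and restriction to subgroups (see \cite{Li,MS,BLS} for examples).

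Our concern is with singular $\lambda$, the analogue of weight one for modular forms. These representations have Plancherel measure zero, so limit multiplicities do not produce them. Index formulas detect at most alternating sums of their multiplicities (\emph{cf.}~\cite{BM}). The degenerate ones, whose arithmetic study was begun by Carayol \cite{Ca}, do not even contribute to the coherent cohomology of Shimura varieties. For many classical groups, existence can be extracted from the endoscopic classification \cite{A3,Mok}. That classification is not available for exceptional groups.

We say that a unitary representation of $G_0$ \emph{occurs virtually} for a lattice $\Gamma$ if it embeds into $\mathrm L^2_{\mathrm{cusp}}(\Gamma'\backslash G_0)$ for some subgroup $\Gamma'$ of finite index in $\Gamma$.

\begin{thm}\label{main}
(a) There are a uniform and a non-uniform arithmetic lattice in $G_0$, for both of which every limit of discrete series occurs virtually. The subgroups $\Gamma'$ may be taken to be congruence subgroups.

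(b) If $G_0$ is of type $G_2$, $F_4$ or $E_8$, then every limit of discrete series occurs virtually for every lattice in $G_0$.
\end{thm}

\begin{exm}
Let $G_0$ be split of type $E_8$, let $\lambda=0$, and let all simple roots of $\b$ be noncompact. Then $\pi(0,\b)$ is an irreducible principal series representation (see \cite{CK}). Its character vanishes on the regular elliptic set, so that no index formula sees it. By Theorem \ref{main}, it is the Archimedean component of a cusp form on a congruence subgroup of $E_8(\Z)$.
\end{exm}

\subsection{Automorphic induction}\label{intai}
Let $E/F$ be a quadratic extension of number fields, with conjugation $\sigma$. Write $C_F$ and $C_E$ for the idele class groups, and $\mathcal W_F\supset\mathcal W_E$ for the Weil groups. Let $G$ be a simply connected, absolutely almost simple group over $F$. We assume that
\begin{equation}\label{hyp}
 \begin{array}{c}G\textrm{ has a maximal $F$-torus $T$ which splits over $E$,}\\ \textrm{and $\sigma$ acts on $X:=X^*(T)$ by $-1$.}\end{array}
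\end{equation}
Thus $T\cong\oU(1)^r$, where $\oU(1)$ is the norm one torus of $E/F$. Condition \eqref{hyp} holds if and only if $G$ splits over $E$ and $\sigma$ acts on the Dynkin diagram by the opposition involution. Indeed, in that case one takes $T=B\cap\sigma(B)$ for a Borel subgroup $B$ over $E$ which is opposite to $\sigma(B)$.

Write $W$ for the Weyl group, and $\wh T\subset\wh G\subset\LL G=\wh G\rtimes\mathcal W_F$ for the dual groups. Let $n_0\in\wh G$ be the Tits lift of the longest element of $W$. Since $\wh G$ is adjoint, $n_0^2=1$. Hence we have an L-embedding
\[
 \xi:\LL T\to\LL G,\qquad t\rtimes w\mapsto\begin{cases}t\rtimes w,&w\in\mathcal W_E;\\ tn_0\rtimes w,&w\notin\mathcal W_E.\end{cases}
\]
Let $\chi$ be a character of the compact group $T(F)\backslash T(\A_F)$. Write $\phi_\chi:\mathcal W_F\to\LL G$ for the composition of its Langlands parameter with $\xi$. On $\mathcal W_E$ it is given by a homomorphism $\chi_E:C_E\to\wh T$, which determines $\chi$. The conjugacy class of $\phi_\chi$ only depends on the orbit $W\chi$.

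Let $u$ be a finite place of $F$ of odd residue characteristic. The maximal compact subgroup of $T(F_u)$ is the product of a finite $2$-group and a profinite group $T_u^+$ of odd order. We say that $\chi$ is \emph{admissible} with respect to a finite set $S$ of such places if the following conditions hold:
\begin{enumerate}
\item[(A1)] at all finite places outside $S$, $E/F$ and $\chi$ are unramified and $G$ is quasi-split;
\item[(A2)] $S$ contains two places which do not split in $E$, and generates the narrow class group of $F$;
\item[(A3)] for all $u\in S$, the stabilizer of $\chi|_{T_u^+}$ in $W$ is trivial;
\item[(A4)] for some $x_0\in C_E$, the stabilizers in $W$ of $\chi_E(x_0)^j$ $(1\le j\le|W|)$ are trivial.
\end{enumerate}
There is no condition at the Archimedean places. Put $G_\infty:=G(F\otimes_\Q\R)$.

\begin{thm}\label{ai}
Suppose that \eqref{hyp} holds and $\chi$ is admissible with respect to $S$. Let $\pi_\infty$ be any representation in the L-packet of $G_\infty$ attached to $\phi_\chi$. Then $\pi_\infty$ is the Archimedean component of a cuspidal automorphic representation of $G(\A_F)$ which, at every finite place $u\notin S$, is unramified with Satake parameter $\phi_\chi(\mathrm{Frob}_u)$.
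\end{thm}

\begin{remarks}
(a) For $\mathrm{SL}_2$ these are the forms of Hecke and Maass, and the theorem goes back to Labesse--Langlands \cite{LL}. In higher rank $T$ is not an endoscopic group of $G$.

(b) We do not identify the components at $S$, and we do not treat characters for which (A3) fails. In particular, Theorem \ref{ai} is not the full functoriality conjecture for $\xi$.
\end{remarks}

When $E/F$ is a CM extension, Theorem \ref{ai} leads to Theorem \ref{main}. When $E$ is real quadratic, it gives the analogues for all split real groups of Maass forms with eigenvalue $1/4$ (Theorem \ref{maass}).

\subsection{A congruence between traces}
The torus $T$ is reached from $G$ by a chain of endoscopic groups. The obstacle to iterating endoscopic transfer is that each step takes a \emph{stable} distribution as its input, and the stable part of a given Hecke eigenspace might vanish.

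We overcome this by integrality. At an auxiliary place, take a regular elliptic element, and sum the character of the automorphic spectrum over the conjugacy classes in its stable class. The sum with all signs positive gives the stable part of the trace formula. The sum with signs given by a quadratic character $\kappa$ gives the stable part for the next group in the chain. The character values are algebraic integers, so the two sums are congruent modulo $2$. The constants match exactly, and the congruence descends to $T$, where the answer is visibly nonzero.

Isolating terms of the trace formula by an auxiliary test function is a standard device (see \cite{Lab}). The powers of $2$ that we exploit are those of the stable multiplicities in \cite{LL,Ko2}. Congruences are used in a different way, to obtain functoriality modulo $p$, in \cite{TV}. We only need the simple trace formula and the ordinary fundamental lemma.

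Section \ref{secchain} constructs the chain and collects the local facts. Section \ref{secproof} is devoted to Theorem \ref{ai}. Sections \ref{first} and \ref{second} contain the two applications. In Appendix \ref{app} we recall how infinitesimal characters are separated.

\section{Endoscopic groups and integral test functions}\label{secchain}

In this section and the next one, we retain the notation and the assumptions of Theorem \ref{ai}.

\subsection{A chain of endoscopic groups}
Let $\Phi\subset X$ be the root system of $G$. Fix a positive system, with half sum $\rho$, simple roots $\alpha_j$ and fundamental weights $\varpi_j$. These weights lie in $X=X_*(\wh T)$. The coroots are the roots of $\wh G$. Write $\wh T[2]$ for the $2$-torsion subgroup of $\wh T$.

\begin{lem}\label{chain}
There are subsystems $\Phi=\Psi_0\supset\Psi_1\supset\dots\supset\Psi_n=\emptyset$ and elements $s_i\in\wh T[2]$ such that
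\[
 \Psi_{i+1}=\{\alpha\in\Psi_i\mid\alpha^\vee(s_i)=1\},
\]
and with the following property. If $2\rho_i$ is the sum of the positive roots in $\Psi_i$, then some $\vartheta_i\in2\rho_i+2X$ is orthogonal to $\Psi_i^\vee$.
\end{lem}
\begin{proof}
For a set $J$ of simple roots, let $\Psi_J$ be the subsystem which it generates, with half sum $\rho_J$. Then $\vartheta=2\rho_J-2\rho$ has the required property for $\Psi_J$. Suppose that $J\ne\emptyset$ has no component of type $G_2$, $F_4$ or $E_8$. Then some $\alpha_j^\vee$ has coefficient $1$ in the highest coroot of its component, and $s=\varpi_j(-1)$ leads from $\Psi_J$ to $\Psi_{J\setminus\{\alpha_j\}}$. This proves the lemma unless $\Phi$ is of one of these three types.

In those cases let $\beta^\vee$ be the highest coroot. Then $\beta$ is a fundamental weight $\varpi_j$. Let $J$ consist of the simple roots other than $\alpha_j$. The element $s_0=\beta(-1)$ gives $\Psi_1=\Psi_J\cup\{\pm\beta\}$. Pairing with $\beta^\vee$ shows that $2\rho-2\rho_J=(h-1)\beta$, where $h$ is the Coxeter number. Since $h$ is even,
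\[
 2\rho_1=2\rho-(h-2)\beta\in2X,
\]
and we take $\vartheta_1=0$. Let $\alpha_k$ be the neighbor of $\alpha_j$. The coefficient of $\alpha_k^\vee$ is $3$ in $\beta^\vee$, and is $1$ in the highest coroot of $\Psi_J$. Hence $s_1=\varpi_k(-1)$ gives $\Psi_2=\Psi_{J\setminus\{\alpha_k\}}$, and we continue as before.
\end{proof}

We take $\vartheta_0=\vartheta_n=0$. Let $W_i$ be the Weyl group of $\Psi_i$. Let $H_i$ be the quasi-split $F$-group with root datum $(X,\Psi_i)$ which splits over $E$, and for which $\sigma$ acts on the based root datum by minus the longest element of $W_i$. Then $H_0$ is the quasi-split inner form of $G$, and $H_n=T$. The torus $T$ embeds in $H_i$, canonically up to stable conjugacy \cite[Corollary 2.2]{Ko1}, and we fix an embedding. We view $\wh H_i$ as a subgroup of $\wh G$. Note that $\sigma$ acts on $Z(\wh H_i)$ by inversion.

We fix a unitary character $\mu$ of $C_E$ such that
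\begin{itemize}
\item $\mu|_{C_F}$ is the quadratic character $\omega$ of $E/F$;
\item $\mu$ is unramified at the finite places not above $S$;
\item at the places above $S$, the order of $\mu$ on the units is a power of $2$.
\end{itemize}
To see that it exists, let $U\subset C_E$ be the image of the product of the unit groups at the finite places not above $S$. An element of $C_F\cap U$ is represented by an idele of $F$ which is a unit at the finite places outside $S$ and is $1$ elsewhere. Hence $\omega$ is trivial on $C_F\cap U$, and it extends to a unitary character of $C_E/U$. A suitable odd power of this extension has all three properties.

\begin{lem}\label{emb}
There are L-embeddings $\xi_i:\LL H_i\to\LL G$, with image $\wh H_i\cdot\xi(\LL T)$, such that $\xi_0$ is the identity, $\xi_n=\xi$, and
\[
 \xi_i(w)=\vartheta_i(\mu(w))\rtimes w\qquad(w\in\mathcal W_E).
\]
\end{lem}
\begin{proof}
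Fix $\tilde\sigma\in\mathcal W_F\setminus\mathcal W_E$. Let $n_i\in\wh H_i$ be the Tits lift of the longest element of $W_i$. It is fixed by the pinned automorphisms of $\wh H_i$, and $n_i^2=(2\rho_i)(-1)=\vartheta_i(-1)$. Two automorphisms of $\wh H_i$ which invert $\wh T$ differ by conjugation by an element of $\wh T$. So for some $t\in\wh T$, the element $m:=n_i^{-1}tn_0\rtimes\tilde\sigma$ acts on $\wh H_i$ as $\tilde\sigma$ does in $\LL H_i$. It commutes with $n_i$. Since $(tn_0\rtimes\tilde\sigma)^2=1\rtimes\tilde\sigma^2$, we get $m^2=\vartheta_i(-1)\rtimes\tilde\sigma^2$. On the other hand,
\[
 \mu(\tilde\sigma^2)=-1\quad\textrm{and}\quad\mu(\tilde\sigma w\tilde\sigma^{-1})=\mu(w)^{-1}\quad(w\in\mathcal W_E).
\]
Therefore $\xi_i(\tilde\sigma):=m$ completes the definition. For $i=0$ and $i=n$ we take $t=1$.
\end{proof}

Put $\eta_i:=\xi_i^{-1}\circ\xi_{i+1}$. Then $(H_{i+1},s_i,\eta_i)$ is an elliptic endoscopic datum for $H_i$, unramified at the finite places outside $S$. Write $\Delta_i$ for its local transfer factors, in the quasi-split normalization of \cite[Section 3.7]{LS} attached to an $F$-splitting of $H_i$. At the finite places outside $S$ we use the hyperspecial subgroups determined by these splittings.

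Haar measures are included in the test functions. We write $\oO_\gamma$ for orbital integrals and $\SO_\gamma$ for stable orbital integrals. A function $f'$ is a transfer of $f$ if
\[
 \SO_{\gamma'}(f')=\sum_\gamma\Delta_i(\gamma',\gamma)\oO_\gamma(f)
\]
for all $\gamma'$ which are strongly regular in $H_i$.

Let $\mathcal H$ be the spherical Hecke algebra of $G$ at the finite places outside $S$. For $h\in\mathcal H$, write $h_i$ for the spherical function on $H_i$ which corresponds to it via $\xi_i$. The fundamental lemma \cite{Ngo,Wa1,Ha} asserts that $h_{i+1}$ is a transfer of $h_i$.

\subsection{Integral test functions}
Fix a prime ideal above $2$ in the ring of all algebraic integers. Let $\CO\subset\C$ be the localization, with maximal ideal $\p$. Roots of unity of $2$-power order are congruent to $1$ modulo $\p$. So are square roots of odd integers.

Let $u\in S$. By (A3), the characters $\chi\circ y$ ($y\in W$) of $T_u^+$ are distinct. They have odd order, so they remain distinct, hence linearly independent, modulo $\p$. Since the regular elements are dense, there is a $G$-regular $\gamma_u\in T_u^+$ such that
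\begin{equation}\label{unit}
 \sum_{y\in W}\chi_u(y\gamma_u)\notin\p.
\end{equation}
Let $\Omega_u$ be the coset of $\gamma_u$ under an open subgroup of $T_u^+$. We take it so small that it consists of $G$-regular elements, all $\chi\circ y$ are constant on it, and the sets $y\Omega_u$ ($y\in W$) are disjoint. Normalize the Haar measure on $T(F_u)$ so that $T_u^+$ has volume $1$. Then compact open subsets of $T_u^+$ have volume in $\CO$, and $\mathrm{vol}(\Omega_u)\equiv1\pmod\p$.

For $t\in W\Omega_u$, the stable class of $t$ in $H_i(F_u)$ is the union of the conjugacy classes $t^x$, where $x$ runs through
\[
 \mathfrak D_{i,u}:=\ker(\oH^1(F_u,T)\to\oH^1(F_u,H_i)).
\]
Let $\kappa_i$ be the quadratic character of $\oH^1(F_u,T)$ defined by $s_i$. We call a test function on $H_i(F_u)$ \emph{integral} if it is supported on these classes and its orbital integrals lie in $\CO$. Every locally constant function on the set of these classes is the orbital integral of a test function supported on them.

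\begin{lem}\label{int}
If $f$ is integral, then $\tr\pi(f)\in\CO$ for every irreducible admissible representation $\pi$ of $H_i(F_u)$.
\end{lem}
\begin{proof}
Let $t$ be a regular element of a compact subgroup. The character value $\Theta_\pi(t)$ is the trace of $t$ on the fixed vectors of a small compact open subgroup normalized by $t$. That operator has finite order, so $\Theta_\pi(t)\in\CO$. By the Weyl integration formula, $\tr\pi(f)$ is a finite sum of integrals of
\[
 |D(t)|\,\Theta_\pi(t^x)\oO_{t^x}(f)
\]
over compact open subsets of $T_u^+$, where $D$ is the Weyl discriminant. No order of a Weyl group appears in the denominator, since the Weyl groups act freely on $W\Omega_u$ and we integrate over fundamental domains. The integrand is locally constant with values in $\CO$, and the lemma follows.
\end{proof}

\begin{lem}\label{tf}
For $t\in W\Omega_u$ and $x\in\mathfrak D_{i,u}$, one has that
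\[
 \Delta_i(t,t^x)=\kappa_i(x)\Delta_i(t,t)\in1+\p.
\]
\end{lem}
\begin{proof}
We inspect the five factors of \cite{LS}. The factors $\Delta_{\mathrm I}$ and $\Delta_{\mathrm{III}_1}$ are signs since $s_i^2=1$, and the second accounts for $\kappa_i(x)$. The factor $\Delta_{\mathrm{IV}}$ is a power of the square root of the residue characteristic.

If $u$ splits in $E$, we use trivial $\chi$-data, and $\Delta_{\mathrm{II}}=1$. Otherwise we use $\mu_u^{\pm1}$. Then $\alpha(t)=z^2$ for a norm one element $z$ in the odd part of the unit group. Thus $\alpha(t)-1=z(z-\sigma z)$, and $(\alpha(t)-1)/a_\alpha\in zF_u^\times$ for the $a$-datum $a_\alpha$. As $\mu_u(z)=1$, the factor $\Delta_{\mathrm{II}}$ is a sign.

In both cases $\Delta_{\mathrm{III}_2}$ is a character of $T(F_u)$ whose composition with the norm from $T(E\otimes F_u)$ is a product of algebraic characters composed with $\mu$. It is trivial on $T_u^+$, since $T_u^+$ consists of norms of elements in the odd part of the units.
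\end{proof}

\subsection{Archimedean transfer}
Let $H$ be $G$ or one of the $H_i$, and put $H_\infty:=H(F\otimes_\Q\R)$. For an irreducible admissible representation $\pi$ of $H_\infty$, write $X_\pi$ for the character of the standard module with Langlands quotient $\pi$. For an L-parameter $\phi$, let $\Pi_\phi$ be its L-packet and put $S_\phi:=\sum_{\pi\in\Pi_\phi}X_\pi$. All Archimedean test functions are assumed to be left and right finite under a maximal compact subgroup. We use the following results (see \cite{Sh1,Sh2,Sh3}, \cite[Chapters 18 and 26]{ABV} and \cite[Chapter IV]{MW}).
\begin{enumerate}
\item[(R1)] The $X_\pi$ form a $\Z$-basis of the virtual characters. The stable virtual characters are spanned by the $S_\phi$. If $\phi$ is bounded, then $S_\phi$ is the sum of the irreducible characters in $\Pi_\phi$. If $H$ is quasi-split, then no $\Pi_\phi$ is empty.
\item[(R2)] Every test function $f$ on $H_{i,\infty}$ has a transfer $f'$ to $H_{i+1,\infty}$. The transfers are characterized by
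\[
 S_{\phi'}(f')=\sum_{\pi\in\Pi_{\eta_i\circ\phi'}}\epsilon(\phi',\pi)X_\pi(f)\qquad\textrm{for all }\phi',
\]
where the $\epsilon(\phi',\pi)$ are fourth roots of unity independent of $f$.
\item[(R3)] Every test function $f$ on $G_\infty$ has a transfer $f'$ to $H_{0,\infty}$ with the same stable orbital integrals. The transfers are characterized by $S_\phi(f')=eS_\phi(f)$ for all $\phi$, with a fixed sign $e$.
\end{enumerate}
In (R2) the coefficients are signs for the Whittaker normalization, which differs from ours by a fourth root of unity. The identities for unbounded parameters follow from the tempered ones by parabolic induction and analytic continuation.

\section{A proof of Theorem \ref{ai}}\label{secproof}

\subsection{The test functions}
Fix a place $u_0\in S$ which does not split in $E$, and put $\mathfrak D_i:=\mathfrak D_{i,u_0}$. This is a group, dual to $\wh T[2]/Z(\wh H_i)[2]$. The Tamagawa number $\tau(H_i)$ equals $|Z(\wh H_i)[2]|$, by the formula of \cite{Ko2,Ko4}. Indeed, the Galois action on $Z(\wh H_i)$ is by inversion through a cyclic group, so that $\ker^1(F,Z(\wh H_i))$ is trivial. Therefore
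\begin{equation}\label{const}
 \tau(H_i)\cdot|\mathfrak D_i|=2^r\qquad(0\le i\le n).
\end{equation}

Define functions on $\Omega_{u_0}$ by $\beta_0:=1$ and $\beta_{i+1}(t):=\Delta_i(t,t)\beta_i(t)$. They take values in $1+\p$. Choose integral functions $f^i_{u_0}$ and, for $i<n$, $g^i_{u_0}$ on $H_i(F_{u_0})$, supported on the stable classes which meet $\Omega_{u_0}$, such that
\[
 \oO_{t^x}(f^i_{u_0})=\beta_i(t),\qquad\oO_{t^x}(g^i_{u_0})=\kappa_i(x)\beta_i(t)\qquad(t\in\Omega_{u_0},\ x\in\mathfrak D_i).
\]
The key observation is that
\begin{equation}\label{half}
 \tfrac12(f^i_{u_0}-g^i_{u_0})\textrm{ is integral.}
\end{equation}

For $u\in S\setminus\{u_0\}$, choose an integral function $f_u^0$ whose stable orbital integrals are $1$ on $W\Omega_u$. Inductively, let $f_u^{i+1}$ be an integral transfer of $f_u^i$. It exists by Lemma \ref{tf}, as we may put all the mass on one conjugacy class in each stable class. The same lemma shows that
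\begin{equation}\label{so}
 \SO_t(f_u^i)\equiv1\pmod\p\qquad(t\in W\Omega_u).
\end{equation}
Put $f_S^i:=\otimes_{u\in S}f_u^i$, and define $g_S^i$ by replacing $f^i_{u_0}$ with $g^i_{u_0}$.

As $T\subset G$, we may also choose a function $f_S^G$ on $\prod_{u\in S}G(F_u)$, with regular support, which has the same stable orbital integrals as $f_S^0$, and whose orbital integrals at $u_0$ are constant on stable classes.

\subsection{Comparison of trace formulas}
Let $H$ be $G$ or one of the $H_i$. The discrete part of the trace formula has the form
\[
 I^H_\disc(f)=\tr(f\mid\mathrm L^2_\disc(H(F)\backslash H(\A_F)))+\textrm{(terms of proper Levi subgroups)}.
\]
The remaining terms are multiples of traces of $f$ composed with an intertwining operator. They are indexed by triples $(M,\pi_M,y)$, where $M$ is a proper Levi subgroup, $\pi_M$ is in its discrete spectrum, and $y\ne1$ is an element of $\mathrm N_H(M)/M$ which fixes $\pi_M$ (see \cite[Section 4]{A2}).

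By (A2), all of our test functions are supported on strongly regular elliptic elements at two places. Hence $I_\disc^H(f)$ equals the sum of the strongly regular elliptic terms \cite[Theorem 7.1]{A2}. Their pre-stabilization (\cite[Section 9]{Ko3}, \cite[Section 6.4]{KS}) reads
\begin{equation}\label{pre}
 I_\disc^H(f)=\tau(H)\sum_\delta\sum_{\kappa\in\mathfrak K(\delta)}\oO^\kappa_\delta(f).
\end{equation}
Here $\delta$ runs through the strongly regular elliptic stable classes of the quasi-split form, and its centralizer $T_\delta$ carries the Tamagawa measure. The group $\mathfrak K(\delta)$ consists of the Galois invariant elements of $\wh T_\delta/Z(\wh H)$ whose image in $\oH^1(F,Z(\wh H))$ is locally trivial. The term $\oO^\kappa_\delta$ is the adelic $\kappa$-orbital integral.

If $\delta$ is stably conjugate at $u_0$ to an element of $\Omega_{u_0}$, then $\mathfrak K(\delta)$ injects into the dual of the local group $\mathfrak D_i$. Thus for $f_S^i$ and $f_S^G$, only $\kappa=1$ contributes to \eqref{pre}. The resulting distributions are stable, and
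\begin{equation}\label{inner}
 I^G_\disc(f_\infty\otimes f_S^G\otimes h)=I_\disc^{H_0}(f_\infty'\otimes f_S^0\otimes h_0)
\end{equation}
for all $h\in\mathcal H$ and all $f_\infty,f'_\infty$ as in (R3).

\begin{prp}\label{step}
Let $0\le i<n$, let $h\in\mathcal H$, and let $f'_\infty$ be a transfer of $f_\infty$ as in (R2). Then
\[
 I^{H_i}_\disc(f_\infty\otimes g_S^i\otimes h_i)=I_\disc^{H_{i+1}}(f'_\infty\otimes f_S^{i+1}\otimes h_{i+1}).
\]
\end{prp}
\begin{proof}
Fix an embedding $\bar F\subset\bar F_{u_0}$. A class $\delta$ which contributes to the left hand side has a unique representative $t\in T(\bar F)$ which lies in $\Omega_{u_0}$. The rule $g(t)=y(g)^{-1}t$ defines a homomorphism $y:\Gal(\bar F/F)\to W_i$, and $T_\delta$ is the twist of $T$ by $y$. By the choice of $g^i_{u_0}$, the only possible contribution of $\delta$ to \eqref{pre} comes from $\kappa=\kappa_i$. Suppose that it is nonzero.

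Then $y$ takes values in the stabilizer of the image of $s_i$ in $\wh T/Z(\wh H_i)$. This stabilizer contains $W_{i+1}$ as a normal subgroup. The quotient is the component group of a semisimple centralizer in an adjoint group, so it is abelian. Let $\bar y$ be the homomorphism to this quotient. At each $u\in S$ the test function is supported on stable conjugates of $T$, so $y$ is trivial on the decomposition group. At each finite $u\notin S$, the homomorphism $\bar y$ is unramified. This is because the $\kappa$-orbital integrals of spherical functions vanish for ramified endoscopic data (\cite[Proposition 7.5]{Ko3}, \cite[Section I.6]{MW}). Now (A2) and class field theory imply that $\bar y$ is trivial.

Hence $y$ takes values in $W_{i+1}$, and $t$ defines a stable class $\delta'$ of $H_{i+1}(F)$. Conversely, each stable class $\delta'$ with a representative $t\in\Omega_{u_0}$ comes from a unique $\delta$ in this way, and $\kappa_i\in\mathfrak K(\delta)$.

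By the product formula \cite[Section 6.4]{LS}, $\oO^{\kappa_i}_\delta$ is the product of the local sums $\sum_\gamma\Delta_i(\delta',\gamma)\oO_\gamma$. Away from $u_0$, these give the stable orbital integral $P(\delta')$ of the function on the right hand side. At $u_0$ the sum is $|\mathfrak D_i|\beta_{i+1}(t)$, by Lemma \ref{tf}. Thus the two sides of the proposition are respectively
\[
 \tau(H_i)|\mathfrak D_i|\sum_{\delta'}\beta_{i+1}(t)P(\delta')\quad\textrm{and}\quad\tau(H_{i+1})|\mathfrak D_{i+1}|\sum_{\delta'}\beta_{i+1}(t)P(\delta'),
\]
with the same measures on the centralizers. They are equal by \eqref{const}.
\end{proof}

\subsection{Isolating the Hecke eigenvalues}
Let $\nu$ be the infinitesimal character of $\pi_\infty$. Write $I^H_{\disc,\nu}$ for the part of $I^H_\disc$ whose infinitesimal characters map to $\nu$, via $\xi_i$ when $H=H_i$. By Lemma \ref{sep} of Appendix \ref{app}, \eqref{inner} and Proposition \ref{step} remain true for these parts. Moreover, with $f_S^i$ at $S$, the $\nu$-part is stable in $f_\infty$.

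The functions at $S$ have been fixed. So only finitely many representations contribute to these $\nu$-parts, for all the groups together and all $h\in\mathcal H$. Each of them defines a character of $\mathcal H$. Let $c$ be the character of $\mathcal H$ defined by $\phi_\chi$. From now on we fix $h\in\mathcal H$ such that $c(h)=1$, and all the other characters in this finite list vanish at $h$.

We shall use Hecke's theorem that the primes of $E$ outside $S$ which are split over $F$ have dense image under every homomorphism from $C_E$ onto a compact Lie group which is unramified outside $S$.

\begin{lem}\label{levi}
With this $h$, the terms of proper Levi subgroups in $I^H_{\disc,\nu}$ vanish.
\end{lem}
\begin{proof}
By (A4) and Hecke's theorem, there is a split place $u\notin S$ at which the Satake parameter of $c$ has trivial stabilizer in $W$. The group $H$ is split at $u$. Suppose that $(M,\pi_M,y)$ has Hecke character $c$. Since $y$ fixes $\pi_M$, the Satake parameter $t\in\wh T$ of $\pi_{M,u}$ is fixed by a non-trivial element of the Weyl group of $H$. The Satake parameter of $c$ is represented by the product of $t$ with a central element of $\wh H$. This is a contradiction.
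\end{proof}

\begin{lem}\label{rigid}
The characters of $T(F)\backslash T(\A_F)$ which are unramified outside $S$ and have Hecke character $c$ are the $|W|$ distinct elements of $W\chi$.
\end{lem}
\begin{proof}
The elements of $W\chi$ have Hecke character $c$, and are distinct by (A3). Let $\chi'$ have Hecke character $c$. Applying Hecke's theorem to $(\chi_E,\chi_E')$, we get $\chi'_E(x)\in W\chi_E(x)$ for all $x\in C_E$. Replacing $\chi'$ by a conjugate, we may assume that $\chi_E'(x_0)=\chi_E(x_0)=:t_0$, with $x_0$ as in (A4). Given $x$, choose $y_j\in W$ such that
\[
 \chi'_E(x)t_0^j=y_j(\chi_E(x)t_0^j)\qquad(0\le j\le|W|).
\]
Then $y_j=y_k$ for some $j>k$. This element fixes $t_0^{j-k}$, and so it is trivial. Hence $\chi'_E(x)=\chi_E(x)$.
\end{proof}

\subsection{The congruence}
Define finite linear combinations of irreducible characters of $H_{i,\infty}$ by
\[
 \Theta_i(f_\infty):=I^{H_i}_{\disc,\nu}(f_\infty\otimes f_S^i\otimes h_i),\qquad
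 \Theta_i^\kappa(f_\infty):=I^{H_i}_{\disc,\nu}(f_\infty\otimes g_S^i\otimes h_i).
\]
By Lemma \ref{levi},
\[
 \Theta_i=\sum_\pi m(\pi)\,\tr\pi_S(f_S^i)\,\Theta_{\pi_{\mathrm{arch}}}.
\]
Here $\pi=\pi_{\mathrm{arch}}\otimes\pi_S\otimes\pi^S$ runs through the representations in the discrete spectrum which are unramified outside $S$, have Hecke character $c$, and have infinitesimal character above $\nu$. The integer $m(\pi)$ is the multiplicity. The same formula holds for $\Theta_i^\kappa$, with $g_S^i$.

By Lemma \ref{int}, all the coefficients lie in $\CO$. By \eqref{half}, the coefficients of $\Theta_i-\Theta_i^\kappa$ lie in $2\CO$. In view of (R1), both assertions also hold in the basis $\{X_\pi\}$. Since $\Theta_i$ is stable, we have
\[
 \Theta_i=\sum_\phi a_i(\phi)S_\phi,\qquad a_i(\phi)\in\CO.
\]
Proposition \ref{step} and (R2) imply that
\[
 \Theta_i^\kappa=\sum_{\phi'}a_{i+1}(\phi')\sum_{\pi\in\Pi_{\eta_i\circ\phi'}}\epsilon(\phi',\pi)X_\pi.
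\]
Compare the coefficients of $X_\pi$ in $\Theta_i$ and $\Theta_i^\kappa$, for a member $\pi$ of the non-empty packet $\Pi_\phi$. We obtain
\begin{equation}\label{cong}
 a_i(\phi)\equiv\sum_{\eta_i\circ\phi'\sim\phi}a_{i+1}(\phi')\pmod\p.
\end{equation}

For the torus, Lemma \ref{rigid} gives
\[
 \Theta_n=\sum_{\chi'\in W\chi}\chi_S'(f_S^n)\,\chi'_\infty.
\]
Modulo $\p$, $f_{u_0}^n$ is the characteristic function of $\Omega_{u_0}$. By \eqref{so}, $f_u^n$ is that of $W\Omega_u$ for the other $u\in S$. Therefore
\[
 \sum_{\chi'\in W\chi}\chi_S'(f_S^n)\equiv\prod_{u\in S}\sum_{y\in W}\chi_u(y\gamma_u)=:b\pmod\p,
\]
and $b\notin\p$ by \eqref{unit}. All the characters $\chi'_\infty$ map under $\xi$ to the Archimedean parameter $\phi_\infty$ of $\phi_\chi$. Iterating \eqref{cong}, we conclude that
\begin{equation}\label{lead}
 a_0(\phi_\infty)\equiv b,\qquad a_0(\phi)\equiv0\quad(\phi\not\sim\phi_\infty)\pmod\p.
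\end{equation}

Finally, \eqref{inner} and (R3) show that
\[
 I^G_{\disc,\nu}(f_\infty\otimes f_S^G\otimes h)=e\sum_\phi a_0(\phi)S_\phi(f_\infty)
\]
on $G_\infty$. Expand the right hand side in irreducible characters. Each $S_\phi$ has integral coefficients. Since $\phi_\infty$ is bounded, the coefficient of $\pi_\infty$ in $S_{\phi_\infty}$ is $1$. By \eqref{lead}, the total coefficient of $\pi_\infty$ is congruent to $b$, and so it is nonzero. By Lemma \ref{levi}, some representation in the discrete spectrum of $G$ has Archimedean component $\pi_\infty$, is unramified outside $S$, and has Hecke character $c$. It is cuspidal because $\pi_\infty$ is tempered \cite{Wal}. This proves Theorem \ref{ai}.

\section{The first application}\label{first}

\subsection{Prescribing the Archimedean component}
Suppose that $F$ is totally real and $E$ is a CM field. Then $T(F_v)$ is a compact Cartan subgroup of $G(F_v)$ for every real place $v$. If $G(F_v)$ is compact, its discrete series consists of all its irreducible representations.

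\begin{thm}\label{cm}
Suppose that \eqref{hyp} holds and that all places above $2$ split in $E$. For each real place $v$, let $\pi_v$ be a limit of discrete series of $G(F_v)$. Then $\otimes_v\pi_v$ is the Archimedean component of a cuspidal automorphic representation of $G(\A_F)$.
\end{thm}
\begin{proof}
Write $\pi_v=\pi(\lambda_v,\b_v)$, with $\lambda_v$ a character of $T(F_v)$. Then $\pi_v$ belongs to the L-packet attached via $\xi$ to $\lambda_v$ (see \cite{Sh2}). It suffices to find an admissible $\chi$ with these Archimedean components.

The group $G$ is split at the places above $2$. So there is a finite set $S$ of places of odd residue characteristic which satisfies (A2), and outside which $E/F$ is unramified and $G$ is quasi-split. We may assume that $S$ contains places of two different residue characteristics. For $u\in S$ above $p$, let $T_u^1$ be the maximal pro-$p$ subgroup of $T(F_u)$. Consider the compact group
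\[
 \mathcal K:=T(F\otimes_\Q\R)\times\prod_{u\in S}T_u^1\times\prod_{u\notin S}T(O_u),
\]
where $T(O_u)$ is the maximal compact subgroup. An element of $T(F)\cap\mathcal K$ has finite order and lies in pro-$p$ groups for two different $p$, so it is trivial. Hence every character of $\mathcal K$ extends to $T(F)\backslash T(\A_F)$.

View $\rho\in X$ as a homomorphism $T\to\oU(1)$. Prescribe $\lambda_v$ at the real places, the trivial character outside $S$, and $\theta_u\circ\rho$ on $T_u^1$. Here $\theta_u$ is a character of the pro-$p$ part of $\oU(1)(F_u)$, whose order $p^a$ is so large that
\begin{equation}\label{large}
 j(y\rho-\rho)\notin p^aX\qquad(1\le j\le|W|,\ 1\ne y\in W).
\end{equation}
The case $j=1$ gives (A3). Choose $x_0$ in the pro-$p$ units above some $u\in S$ such that $\zeta:=\theta_u(x_0/\sigma x_0)$ has order $p^a$. Then $\chi_E(x_0)=\rho(\zeta)^{\pm1}$, and \eqref{large} gives (A4).
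\end{proof}

\subsection{A proof of Theorem \ref{main}}
We use a variant of Borel's construction \cite{Bo}. Put $E_0:=\Q(\sqrt{-7})$, in which $2$ splits. Twist the split group of the type of $G_0$ along $E_0/\Q$ by the Chevalley involution. We obtain a $\Q$-group $G_{\mathrm c}$ with compact real points, which contains a torus $T$ as in \eqref{hyp}.

Since $G_0$ has a compact Cartan subgroup, it is the twist of $G_{\mathrm c}(\R)$ by an element $t$ of order $2$ in the adjoint torus of $T$. This element is rational over $\Q$. For a quadratic extension $F'/F$ with $F$ totally real, let $G$ be the twist of $G_{\mathrm c}$ over $F$ by $t$ along $F'/F$. It still contains $T$, so Theorem \ref{cm} applies with $E=FE_0$.

For $F=\Q(\sqrt2)$ and $F'=\Q(\sqrt[4]2)$, the group $G_\infty$ is the product of $G_0$ and a compact group. Thus the arithmetic subgroups are uniform lattices in $G_0$. For $F=\Q$ and $F'=E_0$, we have $G_\infty=G_0$. A root $\alpha$ with $\alpha(t)=-1$ gives a subgroup $\mathrm{SU}(1,1)\cong\mathrm{SL}_2$ over $\Q$, so the arithmetic subgroups are non-uniform. In both cases, apply Theorem \ref{cm} with the trivial representation at the compact place, if there is one. Part (a) follows by strong approximation.

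In the situation of part (b), every lattice is arithmetic \cite{Ma,Co,GS}. It is therefore commensurable, up to conjugation, with an arithmetic subgroup of a group $G$ over a totally real field $F$, where $G$ is isomorphic to $G_0$ at one real place and is compact at the others. By the Hasse principle, a group of type $G_2$, $F_4$ or $E_8$ splits over every totally imaginary field \cite[Chapter 6]{PR}. Its Dynkin diagram has no automorphisms. Hence \eqref{hyp} holds for $E=F(\sqrt{-7})$, and Theorem \ref{cm} applies again. This completes the proof of Theorem \ref{main}.

\begin{remark}
When $G_0/K$ is Hermitian, the non-degenerate limits of discrete series contribute to the cohomology of automorphic vector bundles \cite{Har}. Theorem \ref{main} shows that each of these contributions is nonzero on some compact Shimura variety, in irregular as well as in regular weight.
\end{remark}

\section{The second application}\label{second}

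Let $F=\Q$ and $E=\Q(\sqrt{21})$. Given a simple type, let $G$ be the simply connected quasi-split group over $\Q$ which splits over $E$, with $\sigma$ acting by the opposition involution. Then $G(\R)$ is split. If $-1\in W$, then $G$ is the Chevalley group.

\begin{thm}\label{maass}
There is a cuspidal automorphic representation of $G(\A_\Q)$ whose Archimedean component is the spherical representation of infinitesimal character $0$, and whose Satake parameters at almost all primes come from a Galois representation with finite image. In particular, on some congruence quotient of the symmetric space of $G(\R)$, the bottom $\|\rho\|^2$ of the $\mathrm L^2$-spectrum of that symmetric space is the Laplace eigenvalue of a cusp form.
\end{thm}
\begin{proof}
By Theorem \ref{ai}, it suffices to find an admissible $\chi$ of finite order which is trivial on $T(\R)$. The ramified primes of $E$ are $3$ and $7$. The units of norm one are $\pm\varepsilon^\Z$, where $\varepsilon=(5+\sqrt{21})/2$.

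Fix a large integer $a$, and let $p\in\{3,7\}$. Since $\varepsilon$ has infinite order, $\oU(1)(\Q_p)$ has a character $\theta_p$ of $p$-power order such that $\theta_p(\varepsilon)$ has order $p^a$. By Schinzel's theorem on primitive divisors \cite{Sc}, there is a prime of $E$ modulo which $\varepsilon$ has order exactly $p^a$. Let $q_p$ be the rational prime below it. For large $a$, the primes $2,3,7,q_3,q_7$ are distinct. The maximal compact subgroup of $\oU(1)(\Q_{q_p})$ has a character $\theta_{q_p}$ of $p$-power order with $\theta_{q_p}(\varepsilon)=\theta_p(\varepsilon)^{-1}$.

The product of these four characters defines a character of
\[
 \mathcal K:=\oU(1)(\R)\times\prod_q\oU(1)(\Z_q)
\]
which is trivial on $\mathcal K\cap\oU(1)(\Q)=\pm\varepsilon^\Z$. Since $\oU(1)(\Q)\mathcal K$ has finite index in $\oU(1)(\A_\Q)$, it extends to an automorphic character $\theta$ of finite order. Put $\chi:=\theta\circ\rho$ and $S:=\{3,7,q_3,q_7\}$. Conditions (A1) and (A2) are clear. For large $a$, \eqref{large} holds for $p=3$ and $p=7$, and it gives (A3) and (A4) as in the proof of Theorem \ref{cm}.
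\end{proof}

\appendix
\section{Separation of infinitesimal characters}\label{app}

For completeness we include the following standard lemma (\emph{cf.}~\cite[Chapter 2, Section 15]{AC}). Let $(H,H')$ be one of the pairs $(H_i,H_{i+1})$, $(G,H_0)$ or $(H_i,H_i)$. In the last case, transfer means equality of stable orbital integrals. Fix test functions $f^\infty$ and $f'^\infty$ on the finite adelic points.

\begin{lem}\label{sep}
Suppose that $I_\disc^H(f_\infty\otimes f^\infty)=I_\disc^{H'}(f'_\infty\otimes f'^\infty)$ whenever $f'_\infty$ is a transfer of $f_\infty$. Then the same holds for the $\nu$-parts.
\end{lem}
\begin{proof}
Fix $f_\infty$ and $f'_\infty$. For an infinitesimal character $\nu'$ of $G_\infty$, let $d(\nu')$ be the difference of the $\nu'$-parts of the two sides. By the trace class theorem \cite{Mu}, the support of $d$ is discrete and $\sum|d(\nu')|<\infty$. Only unitary representations containing one of finitely many types of a maximal compact subgroup contribute. Hence the real parts of the $\nu'$ in the support are bounded.

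Let $m$ be a Weyl invariant Paley--Wiener function of the infinitesimal character. By Arthur's multiplier theorem \cite{A1}, we may modify $f_\infty$ and $f'_\infty$ so that the traces of all representations above $\nu'$ are multiplied by $m(\nu')$. By the spectral characterization of transfer, the new functions still correspond. Therefore $\sum m(\nu')d(\nu')=0$.

Take $m$ with $m(\nu)=1$. It decreases rapidly on the support of $d$, so $|m|\ge1/2$ at only finitely many points of this support. Let $P$ be an invariant polynomial with $P(\nu)=1$ which vanishes at those of these points which differ from $\nu$. Apply the identity to $Pm^N$ and let $N\to\infty$. Dominated convergence gives $d(\nu)=0$.
\end{proof}

For the pair $(H_i,H_i)$ with $f^\infty=f'^\infty$, the lemma says that the $\nu$-part of a stable distribution $I_\disc^{H_i}(\,\cdot\otimes f^\infty)$ is stable.

\end{document}
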